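\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{pr}[tw]{Proposition}
\newtheorem{wn}[tw]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[tw]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\1}{\mathbf{1}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\title{Classification of von Neumann flows with one discontinuity over all irrational rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
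\maketitle

\begin{abstract}
We classify von Neumann special flows with one discontinuity up to isomorphism, with no restriction on the rotations. Two such flows are isomorphic if their slopes agree and an explicit series of return times converges, and they are disjoint otherwise. For $C^r$ roofs we find the sharp Diophantine conditions under which isomorphism reduces to cohomology, and under which it determines the rotation number up to $GL_2(\Z)$.
\end{abstract}

\section{Introduction}

To solve the isomorphism problem in a class of systems one needs invariants that tell the systems apart, and a way to build an isomorphism when the invariants agree. For flows with slowly diverging orbits the model is Ratner's theorem that joinings of horocycle flows are algebraic \cite{Ra}. In this paper we solve the problem for von Neumann flows with one discontinuity. The algebraic answer turns out to be correct only under a Diophantine condition.

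Von Neumann flows are special flows over irrational rotations under piecewise $C^1$ roofs with non-zero sum of jumps. They are weakly mixing \cite{vN,FL04}. Over rotations of bounded type, Fr\k{a}czek and Lema\'nczyk proved that they have a Ratner property \cite{FL06} and that their centralizers consist of lifts of rotations (see the account in \cite{CL}). For almost every rotation they are not isomorphic to their inverses \cite{FKL}. For roofs with one discontinuity, Kanigowski and Solomko \cite{KS} showed that the absolute value of the slope is an isomorphism invariant. Dong and Kanigowski \cite{DK} improved this to disjointness of flows whose slopes differ in absolute value. Sheng \cite{Sh} proved that, for a fixed roof and any $\alpha$, the flows over $\alpha$ and over almost every $\beta$ are spectrally disjoint. These results do not say in general when two flows with the same slope are isomorphic.

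Let $\cT=(T_t)$ and $\cR=(R_t)$ be the special flows over irrational rotations $\alpha,\beta\in(0,1)$ under roofs
$$
f(x)=m+A\big(\{x\}-\tfrac12\big)+\psi(x),\qquad g(x)=m'+A'\big(\{x\}-\tfrac12\big)+\psi'(x),
$$
where $\psi,\psi'\in C^1(\T)$ have mean zero and $\inf f,\inf g>0$. Primes always refer to $\cR$, and derivatives are denoted by dots. The change of variable $x\mapsto-x$ reverses both the rotation and the slope, so \emph{we assume throughout that $A,A'>0$}.

Let $a_n$ and $q_n$ be the partial quotients and denominators of $\alpha$, and let $f^{(l)}$ be the Birkhoff sums of $f$. Put
$$
\Lambda_n=\{0\}\cup\big\{f^{(q_{n-1}+jq_n)}(0)\,:\,0\le j<a_{n+1}\big\}.
$$
The non-zero elements are times of one-sided closest returns of the singular orbit. We compare finite sets $\Lambda,\Lambda'\subset\R$ up to translation by
$$
D(\Lambda,\Lambda')=\min_{u\in\R}\frac1{\#\Lambda+\#\Lambda'}\Big(\sum_{t\in\Lambda+u}d(t,\Lambda')^2+\sum_{t\in\Lambda'}d(t,\Lambda+u)^2\Big),
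$$
where $d(t,t')=\min\{1,|t-t'|\}$.

\begin{tw}\label{main}
If $A=A'$ and there is an even integer $k$ with
\begin{equation}\label{series}
\sum_n D(\Lambda_n,\Lambda'_{n+k})<\infty,
\end{equation}
then $\cT$ and $\cR$ are isomorphic. In all other cases they are disjoint.
\end{tw}

This contains the theorems of \cite{KS} and \cite{DK}. In the normalization $m=m'$ of \cite{KS}, the rotation number is a second invariant.

\begin{wn}\label{cor}
If $m=m'$ and $\cT,\cR$ are not disjoint, then $A=A'$ and $\alpha=\beta$.
\end{wn}

Two natural questions remain. Over the same rotation, does isomorphism come from cohomology of the roofs? For arbitrary means, must $\alpha$ and $\beta$ be \emph{equivalent}, that is, have continued fractions with a common tail? The answers involve two different thresholds. We call $f$ a \emph{$C^r$ roof} if $\psi\in C^r(\T)$, and \emph{linear} if $\psi=0$.

\begin{tw}\label{sharp}
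Let $r\ge1$ be an integer, and consider only $C^r$ roofs.
\begin{enumerate}
\item[(a)] Suppose that $q_{n+1}=O(q_n^{r+1})$. Then two flows over $\alpha$ with $m=m'$ are isomorphic if and only if $f-g(\cdot+b)$ is a measurable coboundary for some $b\in\T$.

If the condition on $\alpha$ fails, then for every linear $f$ there is $g$ with $m'=m$ such that the flows over $\alpha$ are isomorphic but no such $b$ exists.
\item[(b)] Suppose that $q_{n+1}=O(q_n^{\max\{2,r\}})$. Then a flow over $\alpha$ is isomorphic to a flow over $\beta$ only if $\beta$ is equivalent to $\alpha$.

If the condition on $\alpha$ fails, then the flow over $\alpha$ under any linear roof is isomorphic to flows over uncountably many pairwise inequivalent numbers $\beta$.
\end{enumerate}
Both statements hold for $r=\infty$, with the condition that $\alpha$ is not Liouville.
\end{tw}

\paragraph{Idea of the proof.}
Nearby orbits drift apart along the flow at a speed proportional to their distance, and fall back by $A$ when the discontinuity passes between them. In a non-product joining both effects must agree in the two flows. This principle is Ratner's, and we use it in the spirit of \cite{FL06,KS,KLU,DK}. It shows that the joining is the graph of an isomorphism which sends closest returns to closest returns. The Rokhlin towers of the two rotations therefore correspond level by level.

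An orbit crossing the tower of level $n+1$ enters the towers of level $n$ approximately at the times in $\Lambda_n$. So the isomorphism induces a partial matching of $\Lambda_n$ with $\Lambda'_{n+k}$. Different levels are almost independent, and \eqref{series} is a three-series condition for the errors of these matchings.

When $a_{n+1}$ is very large, a small change of the roof can make an orbit lose a whole passage through a tower. This gives the examples in Theorem~\ref{sharp}. They are built as sums of coboundaries, a method used for roofs without jumps in \cite{FKW,GP}.

\section{Basic definitions}

We write $\lambda$ for Lebesgue measure on $\T=\R/\Z$ and $\|\cdot\|$ for the distance to $\Z$. For a function $F$ on $\T$, $\Var F$ is its total variation and $F^0=F-\int F$. The letter $C$ denotes constants that do not depend on $n$.

\subsection{Continued fractions}

Let $p_n/q_n$ be the convergents of $\alpha$, and put
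$$
\theta_n=q_n\alpha-p_n,\quad \omega_n=q_n|\theta_n|,\quad \kappa_n=q_{n-1}/q_n,\quad \rho_n=|\theta_n/\theta_{n-1}|,\quad h_n=mq_n .
$$
The sign of $\theta_n$ is $(-1)^n$, and both $q_n$ and $\theta_n$ satisfy $u_{n+1}=a_{n+1}u_n+u_{n-1}$. Thus $q_{n+2}\ge2q_n$ and $\rho_n\rho_{n+1}\le\frac12$. We have $\|l\alpha\|\ge|\theta_n|$ for $0<l<q_{n+1}$, and
\begin{equation}\label{cf}
q_{n+1}|\theta_n|+q_n|\theta_{n+1}|=1,\qquad 1/\omega_n=a_{n+1}+\kappa_n+\rho_{n+1}.
\end{equation}
The Denjoy--Koksma inequality states that $|(F^0)^{(q_n)}|\le\Var F$. In particular $f^{(q_n)}=h_n+O(1)$. By unique ergodicity, $f^{(l)}=ml+o(|l|)$ and $\dot\psi^{(l)}=o(|l|)$ uniformly. Hence
\begin{equation}\label{c1}
|\psi^{(l)}(x+\delta)-\psi^{(l)}(x)|\le|\delta|\cdot o(|l|)\qquad(|l|\to\infty),
\end{equation}
uniformly in $x$ and $\delta$.

\subsection{Special flows}

We discard the countable set $\Z\alpha$ and let $X$ be the quotient of $(\T\setminus\Z\alpha)\times\R$ by $(x,s)\sim(x+\alpha,s-f(x))$. Classes are written $[x,s]$, and $T_t[x,s]=[x,s+t]$. This is a continuous flow on a Polish space. Its only invariant probability $\mu$ is the normalized Lebesgue measure on $\{0\le s<f(x)\}$. The flow $\cR$ acts on $(Y,\mu')$, defined in the same way. A \emph{joining} is a $(T_t\times R_t)$-invariant probability with marginals $\mu$ and $\mu'$. The flows are \emph{disjoint} if $\mu\otimes\mu'$ is the only joining.

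\subsection{Towers and digits}

Let $J_n$ be the open interval between $0$ and $\theta_n$, and let $I_n=J_{n-1}\cup J_n$. We regard points of $I_n$ as small real numbers. The first return time to $I_n$ is $q_n$ on $J_{n-1}$ and $q_{n-1}$ on $J_n$. The \emph{floors of level $n$} are the intervals $J_{n-1}+i\alpha$ ($0\le i<q_n$) and $J_n+i\alpha$ ($0\le i<q_{n-1}$). They are the components of the complement of $\{i\alpha:0\le i<q_n+q_{n-1}\}$. Between consecutive visits to $J_n$, an orbit visits $J_{n-1}$ after $q_{n-1}+jq_n$ steps, for $0\le j<a_{n+1}$ and possibly for $j=a_{n+1}$.

Let $x_n$ be the last of the points $\dots,x-\alpha,x$ that lies in $I_n$. Call the level $n$ \emph{tall} for $x$ if $x_n\in J_{n-1}$. Of two consecutive levels at least one is tall. If both $n$ and $n+1$ are tall, then $x_n$ is reached from $x_{n+1}$ in $l_n=q_{n-1}+j_nq_n$ steps, where $0\le j_n<a_{n+1}$. Otherwise $x_n=x_{n+1}$, and we put $l_n=0$ and $j_n=*$. The \emph{digit} $j_n$ belongs to $\cA_n=\{*,0,\dots,a_{n+1}-1\}$, ordered as listed. This is a form of the Ostrowski expansion, with the following properties.

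\begin{enumerate}
\item[(D1)] Up to countable sets, points of $I_{n_0}$ correspond bijectively to the choices of tall levels and digits from $n_0$ on that obey the rules above. We have $x_n=\sum_{i\ge n,\,j_i\ne*}(\theta_{i-1}+j_i\theta_i)$. Two points lie on one orbit if and only if their data agree from some level on.
\item[(D2)] Each value $j\neq*$ of $j_n$ has probability $\omega_n$, and $*$ has probability at most $2\omega_n$. Given the set of tall levels, the digits other than $*$ are independent and uniformly distributed.
\item[(D3)] If $c_n\ge0$ and $\sum c_n=\infty$, then $\sum_{j_n\ne*}c_n=\infty$ with probability at least $1/6$.
\end{enumerate}
Property (D2) holds because all floors of a tower have the same length. It gives $\lambda(j_n\ne*)\ge1/3$. If (D3) failed, the sum would be bounded on a set of measure greater than $5/6$, and integrating over that set would give $\sum c_n<\infty$.

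Put $t_n(*)=0$ and $t_n(j)=f^{(q_{n-1}+jq_n)}(0)$ for $0\le j\le a_{n+1}$. Then $\Lambda_n=t_n(\cA_n)$, and $t_n(j+1)-t_n(j)=h_n+O(1)$.

\subsection{Matchings}

Once an even shift $k$ is fixed, we renumber all primed objects so that $n+k$ becomes $n$, and we put $d_n=h_n'-h_n$.

\begin{df}
A \emph{matching} consists of an even shift and of increasing bijections $\pi_n\colon\cM_n\to\cM_n'$ between subsets of $\cA_n$ and $\cA_n'$, defined for all large $n$, such that:
\begin{enumerate}
\item[(i)] every level $n$ is either \emph{regular}, meaning that $\cM_n=\cA_n=\cA'_n=\cM'_n$, or \emph{irregular}, meaning that $*\notin\cM_n\cup\cM_n'$;
\item[(ii)] the numbers $\Delta_n=\big(\#(\cA_n\setminus\cM_n)+\#(\cA'_n\setminus\cM'_n)\big)/a_{n+1}$ are summable.
\end{enumerate}
\end{df}

Both $|a'_{n+1}-a_{n+1}|$ and $|\pi_nj-j|$ are at most $\Delta_na_{n+1}$. At irregular levels $1/a_{n+1}\le\Delta_n$. For $j\in\cM_n$ put
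$$\zeta_n(j)=t_n'(\pi_nj)-t_n(j).$$
By (D2), we can fix $n_0$ so large that $K=\{x:j_n(x)\in\cM_n\text{ for all }n\ge n_0\}$ has measure greater than $5/6$. For $x\in K$ let $\phi x\in I'_{n_0}$ be the point with the same tall levels as $x$ and with digits $\pi_nj_n$.

\section{Main propositions}

The first subsection builds isomorphisms from matchings. The other three prepare the converse.

\subsection{Birkhoff sums}

For $x\in J_n\cup\{\theta_n\}$ and $1\le l\le q_{n+1}$, none of the points $-i\alpha$ with $0<i<l$ lies between $0$ and $x$. Hence
\begin{equation}\label{floor}
f^{(l)}(x)=f^{(l)}(0)+Alx+\psi^{(l)}(x)-\psi^{(l)}(0)+A\1_{\{n\text{ odd}\}}=f^{(l)}(0)+O(1).
\end{equation}
Since $\{i\alpha\}=\{ip_n/q_n\}+i\theta_n/q_n$ for $0\le i<q_n$, we also have
\begin{equation}\label{zero}
f^{(q_n)}(0)=h_n-\tfrac A2+\tfrac A2(q_n-1)\theta_n+\psi^{(q_n)}(0).
\end{equation}
Apply \eqref{floor} at level $n-1$ to the points $\theta_{n-1}+i\theta_n$, sum over $0\le i<j$, and use \eqref{cf} and \eqref{zero}. This gives
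\begin{equation}\label{quad}
t_n(j)-t_n(0)=P_n(j)-P_n(0)+\psi^{(q_{n-1}+jq_n)}(0)-\psi^{(q_{n-1})}(0)+O(1/q_n),
\end{equation}
where
$$P_n(s)=h_ns+(-1)^n\tfrac A2\big(\omega_n(s+\kappa_n)^2-s\big).$$

Define $E_n(x)=\psi^{(l_n)}(x_{n+1})-\psi^{(l_n)}(0)$ and
$$\eta_n=\sup\big\{|\psi^{(l)}(x+\delta)-\psi^{(l)}(x)|:x\in\T,\ 0\le l\le q_{n+1},\ |\delta|\le|\theta_n|\big\}.$$
For a function $\zeta$ on $\cA_n$ let $\|\zeta\|_n^2=a_{n+1}^{-1}\sum_j\zeta(j)^2$.

\begin{lm}\label{bessel}
\begin{enumerate}
\item[(i)] $\sum\eta_n^2<\infty$ and $\sum\|\psi^{(q_n)}\|_\infty^2<\infty$.
\item[(ii)] The series $\sum E_n^0$ converges in $L^2(\lambda)$.
\item[(iii)] If $\zeta_n\colon\cA_n\to\R$ satisfy $\sum\|\zeta_n\|_n^2<\infty$, then $\sum(\zeta_n\circ j_n)^0$ converges in $L^2(\lambda)$.
\end{enumerate}
\end{lm}

\begin{proof}
(i) Let $\cE_n$ be the set of functions $\chi=\pm\sum_{i<l}\1_{U+i\alpha}$, where $l\le q_{n+1}$ and $U$ is an interval of length at most $|\theta_n|$. They satisfy $|\chi|\le1$ and $\Var\chi\le2q_{n+1}$. Take $\chi\in\cE_n$, $\tilde\chi\in\cE_N$ and $n<i\le N$. Cutting Birkhoff sums into blocks of length $q_i$, we get
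$$
|\langle\chi^0,\tilde\chi^0\rangle|\le|\theta_N|\max_{l\le q_{N+1}}\|(\chi^0)^{(l)}\|_\infty\le\frac{2q_{n+1}}{q_i}+\frac{2q_i}{q_{N+1}}.
$$
With $i$ halfway between $n$ and $N$, this yields
\begin{equation}\label{gram}
|\langle\chi^0,\tilde\chi^0\rangle|\le C2^{-|N-n|/4}.
\end{equation}
By Schur's test for the Gram matrix, $\sum\langle\dot\psi,\chi_n\rangle^2\le C\|\dot\psi\|_2^2$ for every choice of $\chi_n\in\cE_n$. Each difference in the definition of $\eta_n$ equals $\langle\dot\psi,\chi\rangle$ for some $\chi\in\cE_n$. Hence $\sum\eta_n^2<\infty$.

Any two points of $\T$ differ by $i\alpha+\delta$ with $0\le i<q_n$ and $|\delta|\le|\theta_{n-1}|$. Also $\psi^{(q_n)}(x+i\alpha)-\psi^{(q_n)}(x)=\psi^{(i)}(x+\theta_n)-\psi^{(i)}(x)$. Since $\psi^{(q_n)}$ has mean zero, it is bounded by $\eta_{n-1}+\eta_n$.

(ii) If $G$ depends only on $x_N$, then the Denjoy--Koksma inequality on the two towers of level $N$ gives
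\begin{equation}\label{cov}
|\Cov(F,G)|\le\Var F\int_{I_N}|G|\,d\lambda .
\end{equation}
Write $E_n(x)=\langle\dot\psi,\chi_{n,x}\rangle$ with $\chi_{n,x}\in\cE_n$. For fixed $u$, the function $x\mapsto\chi_{n,x}(u)$ is monotone on each floor of level $n+1$, so its variation is $O(q_{n+1})$. For $d\ge1$ we have
$$
\Cov(E_n,E_{n+d})=2\eta_{n+d}\langle\dot\psi,G_{n,d}\rangle,\qquad G_{n,d}=\int\chi_{n,x}\,\frac{E_{n+d}^0(x)}{2\eta_{n+d}}\,dx,
$$
where we put $G_{n,d}=0$ if $\eta_{n+d}=0$. The weights in this integral have modulus at most $1$, so the functions $G_{n,d}$ satisfy \eqref{gram}. By \eqref{cov}, $\|G_{n,d}\|_\infty\le Cq_{n+1}/q_{n+d}\le C2^{-d/2}$. Combining the two bounds,
$$|\langle G_{n,d}^0,G_{N,d}^0\rangle|\le C2^{-d/2}2^{-|N-n|/8}.$$
Schur's test and (i) now give $\sum_n|\Cov(E_n,E_{n+d})|\le C2^{-d/4}$. As $|E_n|\le\eta_n$, all the covariances are absolutely summable, which proves (ii).

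(iii) Each symbol of $\cA_n$ occupies at most $2q_n$ floors of level $n+1$, so $\Var(\zeta_n\circ j_n)\le Cq_{n+1}\|\zeta_n\|_n$. Also $\int_{I_N}|\zeta_N\circ j_N|\le C\|\zeta_N\|_N/q_N$. By \eqref{cov}, the covariance of the terms $n<N$ is at most $C2^{-(N-n)/2}\|\zeta_n\|_n\|\zeta_N\|_N$. By (D2) this bound also holds for $n=N$.
\end{proof}

\begin{lm}\label{stab}
If $\sum|\log(a_n'/a_n)|<\infty$, then the sequences $\log(\kappa_n'/\kappa_n)$, $\log(\rho_n'/\rho_n)$ and $\log(\omega_n'/\omega_n)$ are absolutely summable. In particular $q_n'/q_n$ and $\theta_n'/\theta_n$ have positive limits.
\end{lm}

\begin{proof}
We have $\kappa_{n+1}=1/(a_{n+1}+\kappa_n)$ and $\rho_n=1/(a_{n+1}+\rho_{n+1})$. For $0<x\le1\le a$, the function $\log(a+x)$ is $1$-Lipschitz in $\log a$ and $\frac12$-Lipschitz in $\log x$. Hence
$$|\log(\kappa'_{n+1}/\kappa_{n+1})|\le|\log(a'_{n+1}/a_{n+1})|+\tfrac12|\log(\kappa'_n/\kappa_n)|.$$
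The bounded sequence $\log(\rho_n'/\rho_n)$ satisfies the same inequality in the opposite direction of $n$. So both are summable. Finally, $1/\omega_n=1/\kappa_{n+1}+\rho_{n+1}$.
\end{proof}

Let $H_N(x)=\sum_{n_0\le n<N}f^{(l_n)}(x_{n+1})$. This is the time needed to flow from $[x_N,0]$ to $[x_{n_0},0]$.

\begin{pr}\label{expansion}
Let $A=A'$ and let $(\pi_n)$ be a matching.
\begin{enumerate}
\item[(i)] For suitable constants $C_N$, the sequence
$$H'_N(\phi x)-H_N(x)-\sum_{n_0\le n<N}\zeta_n(j_n)-C_N$$
converges in measure on $K$.
\item[(ii)] Suppose that $\sum_na_{n+1}^{-1}\sum_{j\in\cM_n}(\zeta_n(j)-u_n)^2<\infty$ for some constants $u_n$. Then there is an isomorphism that maps the orbit of $[x,0]$ onto the orbit of $[\phi x,0]$ for a.e.\ $x\in K$.
\end{enumerate}
\end{pr}

\begin{proof}
(i) Put $y=\phi x$. The shift is even and the digits $*$ correspond, so \eqref{floor} gives
$$
g^{(l_n')}(y_{n+1})-f^{(l_n)}(x_{n+1})=\zeta_n(j_n)+A(l_n'y_{n+1}-l_nx_{n+1})+E_n'(y)-E_n(x).
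$$
By Lemma~\ref{stab}, corresponding floors have comparable lengths, so $\phi_*(\lambda|_K)\le C\lambda$. Lemma~\ref{bessel}(ii) therefore handles the last two terms.

It remains to show that the middle term is absolutely summable. It vanishes if $j_n=*$. Put $\xi_n=x_n/\theta_{n-1}\in[-1,1]$. Then
$$
\xi_n=(1-j_n\rho_n)\1_{\{j_n\ne*\}}-\rho_n\xi_{n+1},\qquad l_nx_{n+1}=(-1)^n\omega_n(j_n+\kappa_n)\xi_{n+1}\quad(j_n\ne*).
$$
By Lemma~\ref{stab} and the bound $|\pi_nj-j|\le\Delta_na_{n+1}$, passing to the primed data changes the bounded coefficients $\rho_n$, $j_n\rho_n$ and $\omega_n(j_n+\kappa_n)$ by summable amounts. Since $\rho_n\rho_{n+1}\le\frac12$, we get $\sum|\xi_n'-\xi_n|<\infty$, and the claim follows.

(ii) Apply Lemma~\ref{bessel}(iii) to $\zeta_n-u_n$, extended by zero outside $\cM_n$. Together with (i), it shows that $H_N'\circ\phi-H_N$, minus suitable constants, converges in measure on $K$. Along a subsequence it converges a.e.\ to a function $W$. For points $x\in K\cap I_{n_0}$ of convergence put
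$$S[x,s]=[\phi x,s-W(x)].$$
Suppose that $[\tilde x,0]=[x,t]$ for two such points. For large $N$ we have $x_N=\tilde x_N$ and $t=H_N(\tilde x)-H_N(x)$. Then $[\phi\tilde x,0]=[\phi x,t']$ with
$$t'=H'_N(\phi\tilde x)-H'_N(\phi x)=t+W(\tilde x)-W(x).$$
So $S$ is well defined on an invariant set of positive, hence full, measure. It intertwines the flows. By (D1) it maps distinct orbits to distinct orbits, so it is injective. Finally $S_*\mu=\mu'$, because $\cR$ is uniquely ergodic.
\end{proof}

\subsection{Divergence of orbits}

In this subsection $\nu$ is an ergodic joining other than $\mu\otimes\mu'$. By weak mixing, each $R_s$ with $s\ne0$ is ergodic, so a joining invariant under $\mathrm{id}\times R_s$ is the product. Hence
\begin{equation}\label{noshift}
\nu\text{ is invariant under }T_a\times R_b\text{ only if }a=b.
\end{equation}
A point is \emph{generic} if its orbit averages over $[0,L]$ and $[-L,0]$ tend weakly to $\nu$. By \eqref{noshift}, $(z,w)$ and $(z,R_sw)$ cannot both be generic if $s\ne0$. A compact set is \emph{good} if these averages converge uniformly on it. By Egorov's theorem there are good sets of measure arbitrarily close to $1$.

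We now work with sequences and suppress their index. A \emph{window} is a sequence of intervals $W\subset\R$ with $|W|\to\infty$ and $\sup_W|t|=O(|W|)$. Orbits of points from a fixed good set equidistribute along windows.

A \emph{close pair} is a sequence $z=[x,s]$, $\tilde z=[x+\delta,\tilde s]$ with $0\le s<f(x)$, $\delta\to0$ and $\tilde s-s$ bounded. Write $T_tz=[x+l\alpha,s_t]$ with $0\le s_t<f(x+l\alpha)$. The \emph{lag} of the pair is
$$\sigma(t)=f^{(l)}(x+\delta)-f^{(l)}(x)+s-\tilde s,$$
so that $T_{t+\sigma(t)}\tilde z=[x+l\alpha+\delta,s_t]$. The pair \emph{splits} at step $i$, and at time $f^{(i+1)}(x)-s$, if $0$ lies between $x+i\alpha$ and $x+i\alpha+\delta$. Let $N(t)$ count the splittings between times $0$ and $t$, with a minus sign for $t<0$. If $L\delta=O(1)$, then \eqref{c1} gives, uniformly for $|t|\le L$,
\begin{equation}\label{lag}
\sigma(t)=\sigma(0)+\frac{A\delta}{m}\,t-A\sgn(\delta)N(t)+o(1).
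\end{equation}
If $\delta=O(\theta_n)$, there are $O(1)$ splittings in any time interval of length $O(h_{n+1})$.

In the next two lemmas $p=(z,w)$ and $\tilde p=(\tilde z,\tilde w)$, where $z,\tilde z$ and $w,\tilde w$ are close pairs with data $\delta,\sigma$ and $\delta',\sigma'$.

\begin{lm}\label{agree}
Let $W$ be a window on which neither pair splits, both lags are bounded, and $|W|(|\delta|+|\delta'|)=O(1)$. Suppose that $p$ lies in a fixed good set. Suppose also that $\tilde p$ lies in that set, or that $\tilde p=(T_\tau\times R_\tau)p$ with $\tau=O(|W|)$. Then $\sup_W|\sigma-\sigma'|\to0$.
\end{lm}

\begin{proof}
Otherwise, along a subsequence, $\sigma(t_0)\to a$ and $\sigma'(t_0)\to b\ne a$ for some $t_0\in W$. Choose subintervals $W_0\ni t_0$ of $W$ with $|W_0|/|W|\to0$ so slowly that both orbits still equidistribute along $W_0$. By \eqref{lag}, $\sigma\to a$ and $\sigma'\to b$ uniformly on $W_0$. By tightness, both orbits spend most of $W_0$ in a compact set. So for a bounded continuous $F$, the averages over $W_0$ of $F(T_tz,R_tw)$ and of $F(T_{t+a}\tilde z,R_{t+b}\tilde w)$ have the same limit. This contradicts \eqref{noshift}.
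\end{proof}

The next proof chooses between the future and the past, as in \cite{FK,KS}.

\begin{lm}\label{slope}
Let $p,\tilde p$ lie in a fixed good set. Suppose that $L\to\infty$, that $L\delta=O(1)$, and that $z,\tilde z$ split $O(1)$ times in $[-L,L]$. Then
$$L\Big(\frac{A'\delta'}{m'}-\frac{A\delta}{m}\Big)\to0.$$
\end{lm}

\begin{proof}
We may pass to subsequences freely. Put $M=\min\{L,m'/(5|\delta'|)\}$. The splitting steps of $w,\tilde w$ in $[-M,M]$ correspond to the integer points $(i,i')$ of a parallelogram, in which $i$ varies by less than $1/(2|\delta'|)$ and $i\beta-i'$ varies by at most $|\delta'|$. Any two differences of such points have determinant of modulus less than $1$, so the points are collinear. The splitting steps thus form an arithmetic progression. Its difference $q$ tends to infinity, because $\|q\beta\|\le|\delta'|\to0$.

Suppose that the number of these splittings tends to infinity on both $[0,M]$ and $[-M,0]$. Then the first one in the future occurs within $q$ steps. Fix a large $N$. Between the $N$th and the $(N+1)$st splitting there is a window on which $z,\tilde z$ do not split. On this window $\sigma'$ is bounded, $|\sigma'|\ge NA'-C$ and $|\sigma|\le C$, with $C$ independent of $N$. This contradicts Lemma~\ref{agree}.

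So on one of $[0,M]$ and $[-M,0]$ both pairs split $O(1)$ times. That interval contains a window of length comparable to $M$ without splittings. Lemma~\ref{agree} and \eqref{lag} give $M(A'\delta'/m'-A\delta/m)\to0$. If $M/L\to0$, then $M\delta\to0$ while $M|\delta'|=m'/5$, which is impossible. So $M$ is comparable to $L$.
\end{proof}

\subsection{Joinings}

\begin{pr}\label{msj}
Every ergodic self-joining $\nu\ne\mu\otimes\mu$ of $\cT$ is the graph of some $T_s$.
\end{pr}

\begin{proof}
Write $p=([x,s],[y,u])$ with $0\le s<f(x)$ and $0\le u<f(y)$. Put $\gamma=y-x$ and $\Phi_l=f^{(l)}(y)-f^{(l)}(x)$. If $\gamma\in\Z\alpha$ a.e., then both coordinates lie on one orbit, and the time between them is constant by ergodicity. So assume that $\gamma\notin\Z\alpha$ a.e.

\medskip\noindent
\emph{Claim.} There are $c(\gamma)>0$ and three sequences of integers $l=l(\gamma)$ with $l\alpha\to0$, all measurable in $\gamma$, with the following property. At every sufficiently late index and for every $x$, one of the three integers satisfies $c\le|\Phi_l|\le C$.

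\medskip
We first derive a contradiction from the claim. For one of the three sequences, the sets $B=\{c\le|\Phi_l|\le C\}$ satisfy $\limsup\nu(B)\ge1/3$. Put
$$\Theta p=(T\times T)_{f^{(l)}(x)}\,p=([x+l\alpha,s],[y+l\alpha,u-\Phi_l]).$$
The periodic lift of $\nu$ to $(\T\times\R)^2$ is invariant under deck transformations. It is also invariant under simultaneous vertical translations by any amount depending measurably on $(x,y)$. Since $\gamma$ is unchanged, it is invariant under the bijection
$$(x,s,y,u)\mapsto(x+l\alpha,s,y+l\alpha,u-\Phi_l).$$
This bijection maps $B$ into boundedly many fundamental domains, so $\Theta_*(\nu|_B)\le C\nu$. Take a good set $G$ of measure close to $1$. Then some $p\in G$ satisfies $p\in B$ and $\Theta p\in G$ infinitely often. By compactness, $G$ contains $(\mathrm{id}\times T_a)p$ for some $a\ne0$, contrary to \eqref{noshift}.

To prove the claim, let $\epsilon_n$ be the difference between $q_n\gamma$ and the nearest integer. We have
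\begin{equation}\label{modA}
\Phi_l\in A(l\gamma+\Z)+\psi^{(l)}(y)-\psi^{(l)}(x).
\end{equation}
If $\epsilon_n\not\to0$, take $l=q_n$ along a subsequence, and use the Denjoy--Koksma inequality and Lemma~\ref{bessel}(i).

Now let $\epsilon_n\to0$. Kraaikamp and Liardet \cite{KL} proved that if $|\epsilon_n|\le\omega_n/4$ for all large $n$, then $\gamma\in\Z\alpha$. (This is applied in a similar way in \cite{CL}.) So we may work along a subsequence with $\omega_n<4|\epsilon_n|$, and we drop the index $n$. Put $J=\lceil1/(10|\epsilon|)\rceil$. The three integers are $q$ and $\pm Jq$.

Write $\gamma=e\alpha+\gamma_1$ with $0\le e<q$ and $|\gamma_1|\le|\epsilon|/q+|\theta|\le5|\epsilon|/q$. For $l\in\{q,\pm Jq\}$,
$$
\psi^{(l)}(y)-\psi^{(l)}(x)=\big[\psi^{(l)}(y)-\psi^{(l)}(y-\gamma_1)\big]+\big[\psi^{(e)}(x+l\alpha)-\psi^{(e)}(x)\big].
$$
By \eqref{c1} this is $o(J|\epsilon|)+o(J\omega)=o(1)$.

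Next, $\sum_{i<q}\{x+i\alpha\}$ equals $\{qx\}$ plus a constant plus a bounded integer, and this integer vanishes when $\|qx\|>\omega$. So the linear part of $f$ contributes $A(\epsilon+\iota(x))$ to $\Phi_q$, where $\iota(x)$ is a bounded integer. Let $U$ be the short arc between $0$ and $-\epsilon$. Then $\iota(x)=0$ if $qx$ is farther than $\omega$ from $U$. Also $\iota(x)=\pm1$ if $qx$ lies in $U$ farther than $\omega$ from both endpoints, and in that case $l=q$ works.

In the remaining case consider the points $q(x+iq\alpha)$ with $|i|\le J$. They move in steps of length $\omega$, and $J\omega\le\frac25+o(1)$. In one of the two directions only $O(1)$ of them come within $\omega$ of $U$. For the corresponding sign, $\Phi_{\pm Jq}$ is bounded. By \eqref{modA}, its distance from $A\Z$ tends to $A/10$.
\end{proof}

\begin{pr}\label{graph}
Every ergodic joining $\nu\ne\mu\otimes\mu'$ of $\cT$ and $\cR$ is the graph of an isomorphism.
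\end{pr}

\begin{proof}
A good set has finite fibres over $X$. Otherwise it would contain sequences $(z,w)\neq(z,\tilde w)$ with a common limit. If $\delta'=0$, this contradicts \eqref{noshift}. If $\delta'\neq0$, it contradicts Lemma~\ref{slope} with $\delta=0$ and $L=|\delta'|^{-2}$. By symmetry, the fibres over $Y$ are finite too.

Disintegrate $\nu$ into measures $\nu_z$ over $X$, and consider the self-joining $\int\nu_z\otimes\nu_z\,d\mu(z)$ of $\cR$. It is carried by a set with countable sections, so $\mu'\otimes\mu'$ has weight zero in its ergodic decomposition. By Proposition~\ref{msj}, two independent samples from $\nu_z$ almost surely have the form $w,R_sw$. Both $(z,w)$ and $(z,R_sw)$ are generic, so $s=0$. Thus $\nu_z$ is a point mass, and the same holds over $Y$.
\end{proof}

\subsection{Correspondence of towers}

In this subsection $S\colon X\to Y$ is an isomorphism and $\nu$ is its graph. Fix a compact set $G\subset X$ with $\mu(X\setminus G)<\inf f/(100m)$, such that $S$ is continuous on $G$ and its graph over $G$ is good.

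\begin{pr}\label{scales}
We have $A=A'$. After an even shift, $d_n=O(1)$ and $\theta'_n/m'=(1+o(1))\theta_n/m$.
\end{pr}

\begin{proof}
For large $n$ choose $z=[x,s]\in G$ such that $\tilde z=[x+\theta_n,s]\in G$. Then $\tilde z=T_\tau z$ with $\tau=f^{(q_n)}(x)$. The points $Sz=[y,u]$ and $S\tilde z$ form a close pair on one orbit. So their horizontal displacement is $\hat\theta_n=\hat q_n\beta-\hat p_n$ for some integers $\hat q_n,\hat p_n$, and
\begin{equation}\label{ret}
g^{(\hat q_n)}(y)=f^{(q_n)}(x)+o(1).
\end{equation}
By \eqref{ret} and Lemma~\ref{slope} with $L=h_{n+1}$,
$$\hat q_n=(1+o(1))\frac m{m'}\,q_n,\qquad\hat\theta_n=(1+o(1))\frac{Am'}{A'm}\,\theta_n .$$
By \eqref{cf}, the integers
$$|\hat p_{n+1}\hat q_n-\hat p_n\hat q_{n+1}|=\hat q_{n+1}|\hat\theta_n|+\hat q_n|\hat\theta_{n+1}|$$
tend to $A/A'$. So $A/A'$ is an integer. Using $S^{-1}$, so is $A'/A$. Hence $A=A'$, and these determinants equal $1$ for large $n$.

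The signs of $\hat\theta_n$ alternate. Therefore $(\hat q_{n+1},\hat\theta_{n+1})=b(\hat q_n,\hat\theta_n)+(\hat q_{n-1},\hat\theta_{n-1})$ with the integer
$$b=\hat q_{n+1}|\hat\theta_{n-1}|-\hat q_{n-1}|\hat\theta_{n+1}|>0.$$
So $\hat q_n$ increases and $|\hat\theta_n|$ decreases. Now $\beta=(\hat p_n\xi+\hat p_{n-1})/(\hat q_n\xi+\hat q_{n-1})$ with $\xi=-\hat\theta_{n-1}/\hat\theta_n>1$. A unimodular representation of this form with $\hat q_n>\hat q_{n-1}>0$ forces $\hat p_{n-1}/\hat q_{n-1}$ and $\hat p_n/\hat q_n$ to be consecutive convergents of $\beta$ \cite[Theorem 172]{HW}. Thus $\hat q_n=q'_{n+k}$ for a fixed $k$. Comparing the signs of $\hat\theta_n$ and $\theta_n$ shows that $k$ is even. Finally, \eqref{ret} and the Denjoy--Koksma inequality give $d_n=O(1)$.
\end{proof}

Let $V_n(z)$ be the set of times $t$ with $T_tz=[x,0]$ for some $x\in J_n$. Consecutive elements differ by $h_{n+1}+O(1)$ or by $h_{n+1}+h_n+O(1)$.

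\begin{lm}\label{visits}
For a.e.\ $z$ and every $C$, each element $t$ of one of the sets $V_n(z)$, $V_n'(Sz)$ with $|t|\le Ch_{n+1}$ lies within $o(|t|+h_n)$ of an element of the other set, called its \emph{partner}.
\end{lm}

\begin{proof}
Let $(z,Sz)$ be generic, with $z=[x,s]$ and $Sz=[y,u]$. Flow both points backwards for the time $f^{(q_n)}(x-\theta_n)=O(h_n)$. We obtain $[x-\theta_n,s]$ and, since $d_n=O(1)$, a point $[y-\theta'_n,u+O(1)]$. Up to $O(1)$, the splitting times of these two close pairs are $V_n(z)$ and $V_n'(Sz)$. Suppose that, along a subsequence, only one of the pairs splits within $\varepsilon(|t|+h_n)$ of $t$. By Lemma~\ref{agree}, the lags agree up to $o(1)$ on windows just before and just after $t$. But one lag jumps by $A$ at $t$ and the other does not.
\end{proof}

Let $\tau_n\le0$ be the last non-positive element of $V_n(z)$, and let $\tau_n'$ be its partner. Put
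$$T_{\tau_n}z=[x^{(n)},0],\qquad R_{\tau_n'}Sz=[y^{(n)},0],\qquad U_n(z)=\tau_n'-\tau_n=o(h_{n+1}).$$
The digits of $z$ are those of its base point $x$. Note that $x_n=x^{(n-1)}$ if the level $n$ is tall, and $x_n=x^{(n)}=x^{(n-2)}$ if it is not.

\begin{pr}\label{offset}
There are constants $C$ and $c_n$ such that, for a.e.\ $z$ and all large $n$:
\begin{enumerate}
\item[(i)] $|U_n(z)-c_n|\le C$;
\item[(ii)] if $j_n\ne*$, then $y^{(n-1)}$ is reached from $y^{(n)}$ in $q'_{n-1}+j'q'_n$ steps, where $0\le j'\le a'_{n+1}$, and $j'=0$ if $j_n=0$.
\end{enumerate}
\end{pr}

\begin{proof}
(i) Let $z$ and $\bar z$ satisfy Lemma~\ref{visits} and the ergodic theorem for $\1_G$. It suffices to show that $|U_n(z)-U_n(\bar z)|\le C$ for large $n$; we then fix $\bar z$ and put $c_n=U_n(\bar z)$.

By the choice of $G$, there are $i\in[q_{n+1}/3,2q_{n+1}/3]$ and $s\in[0,\inf f)$ such that both $[x^{(n)}+i\alpha,s]$ and $[\bar x^{(n)}+i\alpha,s]$ lie in $G$. These points form a close pair with $|\delta|<|\theta_n|$ and $\sigma(0)=0$. Their images form a close pair
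$$[y^{(n)}+i'\beta,u],\qquad[\bar y^{(n)}+i''\beta,u+o(1)],$$
where $m'i'$ and $m'i''$ both equal $mi+o(h_{n+1})$. By Lemma~\ref{slope}, $h_{n+1}(\delta'/m'-\delta/m)\to0$. In particular $\delta'=O(\theta_n')$.

Suppose that $i'\ne i''$. The two base points then lie in different floors, so $i'\beta$ or $(i'+q_n')\beta$ lies between them. Hence the second pair splits at a negative time later than $-mi-h_n-o(h_{n+1})$. The first pair does not split at any step in $(-i-q_n-q_{n+1},0]$, because $l\alpha\notin J_n$ for $-q_{n+1}<l<q_n+q_{n+1}$. By \eqref{lag}, $|\sigma-\sigma'|\ge A-o(1)$ on the interval $-mi-h_n-[h_{n+1}/4,h_{n+1}/2]$. This interval contains a window without splittings, which contradicts Lemma~\ref{agree}.

So $i'=i''$. We have $U_n(z)=f^{(i)}(x^{(n)})+s-g^{(i')}(y^{(n)})-u$, and the same formula holds for $\bar z$ up to $o(1)$. Now (i) follows from \eqref{floor}.

(ii) Let $\tau^+$ be the element of $V_n(z)$ following $\tau_n$, and let $\tau'^+$ be its partner. Lemma~\ref{visits} is symmetric in the two flows, so $\tau_n'$ and $\tau'^+$ are consecutive in $V_n'(Sz)$. We have
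$$\tau^+-\tau_{n-1}\ge\max\{\tau^+,h_n-O(1)\},\qquad|\tau_n|\le\tau_{n-1}-\tau_n+O(h_n).$$
By Lemma~\ref{visits} at levels $n$ and $n-1$, it follows that $\tau'^+>\tau'_{n-1}$ and
$$\tau'_{n-1}-\tau_n'=(1+o(1))(\tau_{n-1}-\tau_n)+o(h_n)>-h_n/2 .$$
A visit to $J'_{n-1}$ is followed by at least $q_n'$ steps before the next visit to $J'_n$. So $\tau_n'<\tau'_{n-1}<\tau'^+$, which gives $0\le j'\le a'_{n+1}$. If $j_n=0$, the displayed difference is $h_{n-1}+o(h_n)$, so $j'=0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\paragraph{Sufficiency.}
Assume that $A=A'$ and that \eqref{series} holds. Let $u_n$ realize the minimum in $D_n=D(\Lambda_n,\Lambda_n')$. Match $j$ with $j'$ when $|t_n'(j')-t_n(j)-u_n|<1$. The gaps in both sets tend to infinity, so for large $n$ this is an increasing partial bijection. If some symbol is unmatched, also remove the pairs that contain a $*$.

Since $D_n\to0$, the numbers $a_{n+1}$ and $a'_{n+1}$ are comparable. Hence
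$$\Delta_n+a_{n+1}^{-1}\sum_{j\in\cM_n}(\zeta_n(j)-u_n)^2\le CD_n.$$
Proposition~\ref{expansion}(ii) gives an isomorphism.

\paragraph{Necessity.}
Suppose that the flows are not disjoint. By Proposition~\ref{graph} there is an isomorphism $S$, and by Proposition~\ref{scales} we have $A=A'$. We prove \eqref{series} in five steps. When $n$ is clear, we write $a=a_{n+1}$ and $a'=a'_{n+1}$.

\medskip\noindent
\textbf{Step 1: the matching.}
Put $b_n=c_{n-1}-c_n$. If $j_n\neq*$, then $U_{n-1}-U_n=t_n'(j')-t_n(j_n)+O(1)$, by Proposition~\ref{offset}(ii) and \eqref{floor}. So there is a constant $C_1$ such that, for a.e.\ $z$ and all large $n$, the digit $j=j_n\ne*$ satisfies
\begin{equation}\label{accept}
|t_n'(j')-t_n(j)-b_n|\le C_1\quad\text{for some }0\le j'\le a',\text{ with }j'=0\text{ if }j=0.
\end{equation}
Let $N_n$ be the number of $j\in\{0,\dots,a-1\}$ for which \eqref{accept} fails. By (D2), (D3) and the second Borel--Cantelli lemma, $\sum N_n/a_{n+1}<\infty$. For large $n$ the map $j\mapsto j'$ is well defined and increasing, so $a\le a'+1+N_n$. Applying the same argument to $S^{-1}$ gives $a'\le a+1+N_n'$ with $\sum N_n'/a'_{n+1}<\infty$.

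Suppose that $N_n=0$. Then $0\mapsto0$, and $b_n=O(1)$ because $t_n'(0)-t_n(0)=d_{n-1}+O(1)$. The gaps of both sequences are $h_n+O(1)$, so $j'=j$ for all $j$. Also
$$t_n(a-1)=h_{n+1}-h_n+O(1)=t_n'(a'-1)+O(1),$$
so $a=a'$. We declare such a level regular.

If $N_n\ge1$, let $\pi_n$ be the map $j\mapsto j'$, restricted to those $j$ for which $j'<a'$. Then $\Delta_n\le C(N_n/a+N_n'/a')$. So $(\pi_n)$ is a matching.

\medskip\noindent
\textbf{Step 2: $S$ follows $\phi$.}
Take a typical $z$ with base point $x\in K$, and let $n$ be large. If the level $n$ is tall, put $y_n=y^{(n-1)}$ and $\hat U_n=U_{n-1}$. Otherwise put $y_n=y^{(n)}$ and $\hat U_n=U_n$.

In the second case $j_{n-1}=j_n=*$, so both of these levels are regular and $b_{n-1},b_n=O(1)$. Also $\tau_n=\tau_{n-2}$. Hence $\tau_n'-\tau'_{n-2}=O(1)$. Both times belong to $V'_{n-2}(Sz)$, so they are equal, and $y_{n-1}=y_n=y_{n+1}$.

Together with Proposition~\ref{offset}(ii), this shows that the points $y_n$ obey the recursion with digits $\pi_nj_n$. By (D1), $y_n=(\phi x)_n$. Thus
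\begin{equation}\label{follows}
S\text{ maps the orbit of }[x,0]\text{ onto the orbit of }[\phi x,0]\text{ for a.e. }x\in K.
\end{equation}
Moreover, $\hat U_n-\hat U_{n+1}=g^{(l'_n)}(y_{n+1})-f^{(l_n)}(x_{n+1})$ and $\hat U_n=c_{n-1}+O(1)$. Summing over $n$, we see that $H_N'(\phi x)-H_N(x)+c_{N-1}$ is bounded in $N$ for a.e.\ $x\in K$.

\medskip\noindent
\textbf{Step 3: variances.}
Put $\zeta_n(j)=b_n$ for unmatched $j\ne*$, and $\zeta_n(*)=0$. Let $\bar\zeta_n$ and $v_n$ be the mean and the variance of $\zeta_n$ on $\{0,\dots,a-1\}$. By Step 2 and Proposition~\ref{expansion}(i), the sums $\sum_{n_0\le n<N}\zeta_n(j_n)$, minus suitable constants, are bounded in probability on $K$.

Given the tall levels, the summands are independent and have uniformly bounded oscillation. Suppose that $\sum v_n=\infty$. By (D3), the conditional variances of the sums tend to infinity on a set of measure at least $1/6$. By the central limit theorem, on that set the probability that the sum lies in a given interval of fixed length tends to zero. This is impossible, since $\lambda(K)>5/6$. Hence $\sum v_n<\infty$.

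\medskip\noindent
\textbf{Step 4: $\sum d_n^2<\infty$.}
Let $n$ be irregular. The $a$ gaps $t_n(j+1)-t_n(j)$ equal $h_n+O(1)$, and their sum is $ah_n+O(1)$. The analogous statements hold for $\cR$. Let $M=a-O(\Delta_na)$ be the number of gaps with both endpoints in $\cM_n$. Their total length is $Mh_n+O(\Delta_na)$. The map $\pi_n$ sends them to gaps of total length $Mh_n'+O(\Delta_na)$. These gaps form $O(\Delta_na)$ runs, and by \eqref{accept} the length of each run changes by $O(1)$. Hence $d_n=O(\Delta_n)$.

At a regular level $d_{n+1}=ad_n+d_{n-1}$, so $ad_n^2=d_{n+1}d_n-d_nd_{n-1}$. At an irregular level the right-hand side is $O(\Delta_n)$, since $(d_n)$ is bounded. The sum of the right-hand sides over all levels telescopes and stays bounded. Therefore $\sum d_n^2<\infty$.

\medskip\noindent
\textbf{Step 5: conclusion.}
Take $u=\bar\zeta_n$ in the definition of $D_n$. At irregular levels this gives $D_n\le C(v_n+\Delta_n)$. At regular levels we use $(\zeta_n(0)-\bar\zeta_n)^2\le av_n$ and get
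$$D_n\le v_n+\bar\zeta_n^2/(a+1)\le3v_n+2\big(t_n'(0)-t_n(0)\big)^2.$$
The sequence $t_n'(0)-t_n(0)$ is square summable by \eqref{zero}, Step 4, Lemma~\ref{stab} and Lemma~\ref{bessel}(i). This proves \eqref{series}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
If $m=m'$, then Step 4 gives $q'_{n+k}=q_n$ for large $n$, in the original numbering. Hence $[a_{n+1};a_n,\dots,a_1]=[a'_{n+k+1};a'_{n+k},\dots,a'_1]$. The two continued fraction expansions of a rational number differ in length by one, and $k$ is even. So $k=0$ and $a_i=a_i'$ for all $i$.
\end{proof}

\section{Proof of Theorem \ref{sharp}}

\subsection{Rigidity}

Let $S$ be an isomorphism between flows with $C^r$ roofs, and take the matching constructed in the previous section. Put $B_n=1+a_{n+1}q_n^{1-r}$.

\begin{lm}\label{remez}
Suppose that $B_n=O(q_n)$. Then at all large irregular levels $\pi_nj=j+e_n$, with $e_n$ independent of $j$. Moreover, the oscillation of $P_n'(s+e_n)-P_n(s)$ on $[0,a_{n+1}]$ is $o(B_n)$.
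\end{lm}

\begin{proof}
By Fourier expansion and the Cauchy--Schwarz inequality, $\sum_{i<q}\psi(x+i/q)=o(q^{1-r})$ uniformly. Replacing the points $x+ip_n/q_n$ by $x+i\alpha$ changes this sum by
$$\theta_n\sum_{i<q_n}\frac i{q_n}\big(\dot\psi(x+i\alpha)+o(1)\big),$$
which is $o(\omega_n)$ by partial summation. So $\psi^{(q_n)}=o(B_n/a_{n+1})$, and \eqref{quad} gives $t_n(j)-t_n(0)=P_n(j)-P_n(0)+o(B_n)$. The same holds for $\cR$.

Write $a=a_{n+1}$. For integers $|e|\le\Delta_na$, put $Q_e(s)=P_n'(s+e)-P_n(s)-u$. Here the constant $u$ is chosen so that $\zeta_n(j)-\bar\zeta_n=Q_{\pi_nj-j}(j)+o(B_n)$ on $\cM_n$. On $[0,a]$ we have $\dot Q_e=o(1)$ and $Q_{e+1}-Q_e=h_n+O(1)$. Since $v_n\to0$ and $\Delta_n\to0$, there is $\varepsilon_n=o(B_n)$ such that the sets $\{|Q_e|\le\varepsilon_n\}$ cover $[0,a]$ up to a set of length $o(a)$.

Choose $\varepsilon_n'=o(B_n)$ with $\varepsilon_n/\varepsilon_n'\to0$. The sets $Z_e=\{s\in[0,a]:|Q_e(s)|\le\varepsilon_n'\}$ are disjoint. If $Z_e\ne[0,a]$, then $|Q_e|$ attains the value $\varepsilon_n'$ on each component of $Z_e$. Since $Q_e$ has degree at most two, the set $\{|Q_e|\le\varepsilon_n\}$ then fills a proportion $O(\sqrt{\varepsilon_n/\varepsilon_n'})$ of $Z_e$. This cannot happen for every $e$. So $Z_{e_n}=[0,a]$ for some $e_n$. Finally, $Q_{\pi_nj-j}(j)=O(1)+o(B_n)=o(h_n)$ for every $j\in\cM_n$, which forces $\pi_nj-j=e_n$.
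\end{proof}

\emph{Part (a).} Here $B_n=O(q_n)$, and the shift is $k=0$. Take $n_0$ large. By Lemma~\ref{remez} and (D1), $\phi x=x+b$ on $K\cap I_{n_0}$, where $b$ is the sum of $e_n\theta_n$ over the irregular levels $n\ge n_0$. By \eqref{follows} and ergodicity, $S[x,0]=[x+b,W(x)]$ a.e.\ for a measurable function $W$. Equivariance gives
$$f(x)-g(x+b)=W(x+\alpha)-W(x).$$
Conversely, any solution of this equation defines an isomorphism by the same formula.

\emph{Part (b).} We show that $a'_{n+1}=a_{n+1}$ for large $n$. If $r\le2$, then $a_{n+1}=O(q_n)$. Since $d_n\to0$,
$$(a'_{n+1}-a_{n+1})h_n'=d_{n+1}-a_{n+1}d_n-d_{n-1}=o(q_n),$$
and the claim follows. If $r>2$, then $B_n=O(1)$. The leading coefficient of the polynomial in Lemma~\ref{remez} then gives $a_{n+1}^2(\omega_n'-\omega_n)\to0$ along irregular levels. Hence $1/\omega_n'-1/\omega_n\to0$ along these levels, and the claim follows from \eqref{cf} and Lemma~\ref{stab}.

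A number that is not Liouville satisfies both conditions for some finite $r$. This covers $r=\infty$.

\subsection{Examples}

Let $f$ be linear. We choose levels $\cN=\{n_1<n_2<\cdots\}$ from a subsequence along which the relevant condition on $\alpha$ fails, and put $\varepsilon_{n_i}=2^{-i-4}$. In both examples
$$
g=m'+A\big(\{x\}-\tfrac12\big)+\sum_{n\in\cN}\psi_n,\qquad\psi_n(x)=\Psi_n\big((-1)^nq_n'(x+\beta)\big)-\Psi_n\big((-1)^nq_n'x\big),
$$
where $\Psi_n\in C^\infty(\T)$ vanishes on $[-\varepsilon_n,\varepsilon_n]$. We have
\begin{equation}\label{norm}
\|\psi_n\|_{C^r}\le|\theta'_n|(q_n')^r\|\Psi_n\|_{C^{r+1}}.
\end{equation}
We take the $n_i$ so large that $\omega_n'<\varepsilon_n$ on $\cN$, and that the bounds \eqref{norm} found below have a small sum. For $r=\infty$ we use the $C^i$ norm for $n=n_i$. Then $g$ is a positive $C^r$ roof.

The Birkhoff sums of $\psi_n$ telescope. Let $l=q'_{N-1}+jq'_N\le q'_{N+1}$. If $N\ne n$, then $\|q_n'l\beta\|\le\omega_n'$, so $\psi_n^{(l)}(0)=0$. If $N=n$, then $\psi_n^{(l)}(0)=\Psi_n(\xi_j)$, where $\xi_j=\omega_n'(j+\kappa_n')$. Thus the perturbation adds $\Psi_n(\xi_j)$ to $t_n'(j)$ for $n\in\cN$ and changes nothing at the other levels.

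\emph{Part (a).} Take $\beta=\alpha$ and $m'=m$. The difference $P_n(j)-P_n(j+1)$ is an affine function of $\xi_{j+1}$ with coefficients $O(q_n)$. Let $\Psi_n$ equal this function on $[\frac12+\varepsilon_n,1-2\varepsilon_n]$ and vanish on $[-\varepsilon_n,\frac12]$. With a standard cut-off, \eqref{norm} is $O(\varepsilon_n^{-r-1}q_n^{r+1}/q_{n+1})$, which can be made as small as we wish.

For $n\in\cN$ put $\pi_nj=j$ if $\xi_j\le\frac12$, and $\pi_nj=j+1$ if $\xi_{j+1}\in[\frac12+\varepsilon_n,1-2\varepsilon_n]$. Then $\Delta_n=O(\varepsilon_n)$, and $\zeta_n=O(1/q_n)$ by \eqref{quad}. The other levels are regular, with $\zeta_n=0$. Proposition~\ref{expansion}(ii) gives an isomorphism.

If $f-g(\cdot+b)$ were a coboundary, we would get a second isomorphism, which maps the orbit of $[x,0]$ onto that of $[x+b,0]$. By Proposition~\ref{msj}, the two would differ by some $T_s$. Then $\phi x-x\in b+\Z\alpha$ a.e.\ on $K\cap I_{n_0}$. But on this set
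$$\phi x-x=\sum_{n\in\cN,\ n\ge n_0}(\pi_nj_n-j_n)\theta_n .$$
The coefficients are conditionally independent and take each of the values $0,1$ with probability at most $2/3$. The numbers $\theta_n$, $n\in\cN$, decrease so fast that distinct coefficient sequences give distinct sums. So the distribution of $\phi x-x$ has no atoms, a contradiction.

\emph{Part (b).} Choose $\cN$ so that, in addition, $\sum_{n\in\cN}q_n^2/q_{n+1}$ is small. Define $\beta$ by $a'_{n+1}=a_{n+1}+\1_{\cN}(n)$, and put $m'=m\lim q_n/q_n'$. By the proof of Lemma~\ref{stab}, all the ratios $q_n'/q_n$ are close to $1$. So $m'$ is close to $m$, and the constants below do not depend on $\cN$.

The numbers $w_n=q_nd_{n+1}-q_{n+1}d_n$ satisfy $w_0=0$ and $w_n+w_{n-1}=\1_{\cN}(n)q_nh_n'$. Since $d_n/q_n\to0$, we have $d_n=-q_n\sum_{i\ge n}w_i/(q_iq_{i+1})$. Therefore
$$\sum_n|d_n|\le C\sum_i\frac{|w_i|}{q_{i+1}}\le C\sum_{n\in\cN}\frac{q_n^2}{q_{n+1}}<\infty .$$

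We declare the levels $n\notin\cN$ regular. For them $a_{n+1}d_n=d_{n+1}-d_{n-1}$. Using \eqref{cf}, we get for $0\le j<a_{n+1}$
$$|P_n'(j)-P_n(j)|\le|d_{n+1}|+|d_{n-1}|+C|\kappa_n'-\kappa_n|+C|\rho'_{n+1}-\rho_{n+1}|.$$
By \eqref{zero}, \eqref{quad} and Lemma~\ref{stab}, $\max|\zeta_n|$ is summable over these levels.

Now let $n\in\cN$ and $a=a_{n+1}$. Here $ad_n=d_{n+1}-d_{n-1}-h_n'=O(q_n)$. The polynomial $Q(s)=P_n'(s+e)-P_n(s)$ has
$$\dot Q(0)=d_n+(-1)^nA\big(\omega_n'(e+\kappa_n')-\omega_n\kappa_n\big),\qquad\ddot Q=(-1)^nA(\omega_n'-\omega_n)=O(a^{-2}).$$
Choose an integer $e=O(q_n)$ with $\dot Q(0)=O(1/a)$. Then $Q(0)-Q(j)$ is a quadratic polynomial in $\xi_{j+e}$ with bounded coefficients. Let $\Psi_n$ equal this polynomial on $[2\varepsilon_n,1-2\varepsilon_n]$. Then \eqref{norm} is $O(\varepsilon_n^{-r-1}q_n^r/q_{n+1})$, which is again as small as we wish.

Put $\pi_nj=j+e$ for those $0\le j<a$ with $\xi_{j+e}\in[2\varepsilon_n,1-2\varepsilon_n]$. Then $\Delta_n=O(\varepsilon_n+q_n/a)$ is summable over $\cN$, and $\zeta_n$ is constant up to $O(1/q_n)$. Proposition~\ref{expansion}(ii) gives an isomorphism.

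The construction works equally for every infinite subset of $\cN$, and different subsets give different numbers $\beta$. Equivalence classes are countable, so uncountably many of these numbers are pairwise inequivalent. \qed

\section{Concluding remarks}

The examples need a non-linear roof on at least one side. If both roofs are linear, the proof of Lemma~\ref{remez} works with $B_n=1$ for every $\alpha$, so $\beta$ must be equivalent to $\alpha$.

Roofs with several discontinuities are not treated here. The proof of Lemma~\ref{slope} uses that all jumps of the lag have the same sign. The towers are also adapted to a single singular orbit.

\end{document}
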